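# Low-dimensional representations of the mapping class groups beyond the linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complex representations of the mapping class group of a closed surface of genus $g\geq15$ in all dimensions less than $\binom{2g}{3}-2g$. There are exactly six indecomposable ones, and the bound is optimal. In particular, the least dimension of a representation which does not factor through the symplectic group is $2g^2+g-1$. For a surface with one boundary component, we classify the representations of dimension less than $2g^2+3g-1$, which is the least dimension in which the Johnson kernel can act non-trivially. In that case, continuous families of representations first appear in dimension $2g^2+g-1$.

## Introduction

Let $\Sigma_{g,1}$ be a compact connected oriented surface of genus $g$ with one boundary component, and let $\Gamma_{g,1}$ be its mapping class group. Capping the boundary gives surjections $\Gamma_{g,1}\to\Gamma_g^1\to\Gamma_g$ onto the mapping class groups of the once-punctured and of the closed surface. In this paper, we determine all the complex representations of these groups, semisimple or not, up to a dimension which is quadratic or cubic in $g$; see Theorems A–C below.

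**Low-dimensional representations.** The basic examples are $H:=H_1(\Sigma_{g,1};\mathbb C)$ and the first homology group $\tilde H$ of the unit tangent bundle, studied by Trapp [Tra92]. The latter is a non-split extension $0\to\mathbb C\to\tilde H\to H\to0$.

Franks and Handel [FH13] and Korkmaz [Kor23] prove that, for $g\geq3$, the only non-trivial representation of dimension at most $2g$ is $H$. Kasahara [Kas24] treats the dimension $2g+1$. Kaufmann, Salter, Zhang and Zhong [KSZZ25] reach the dimension $3g-3$, where the only indecomposable representations are still $\mathbb C$, $H$, $\tilde H$ and $\tilde H^\vee$. Brevidelli [Bre] excludes faithful representations up to the dimension $4g-4$.

All these bounds are linear in $g$. They leave open where the above list stops being complete, what replaces it, and in which dimension $\Gamma_g$ first has a representation which is non-trivial on the Torelli group.

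**Extensions of symplectic representations.** Let $\omega\in\Lambda^2H$ be the symplectic element. We consider the irreducible representations
$$L:=\Lambda^2H/\mathbb C\omega,\qquad S:=\mathrm{Sym}^2H,\qquad W:=\Lambda^3H/(\omega\wedge H).$$
Their dimensions are $2g^2-g-1$, $2g^2+g$ and $d(g):=\binom{2g}3-2g$ respectively.

The group $\mathrm{Ext}^1_{\Gamma_{g,1}}(H,L)$ has dimension two; see §1.2. Each point $p$ of the associated projective line $\mathbb P^1$ thus defines a non-split extension
$$0\to L\to E_p\to H\to0 .$$
Exactly one of them factors through $\Gamma_g$, and we denote it by $E$. We also set $\tilde E_p:=E_p\times_H\tilde H$.

**Closed surfaces.** The classification is shortest in the closed case.

**Theorem A** (Theorem 3.4). *Let $g\geq15$. Every representation of $\Gamma_g$ of dimension less than $\binom{2g}3-2g$ is a direct sum of copies of the six indecomposable representations*
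$$\mathbb C,\quad H,\quad L,\quad S,\quad E,\quad E^\vee .$$

The representation $W$ shows that the bound is optimal.

**Surfaces with one boundary component or puncture.** Here the list is no longer finite.

**Theorem B** (Theorem 3.5). *Let $g\geq15$. Every representation of $\Gamma_{g,1}$ or $\Gamma_g^1$ of dimension less than $2g^2+3g-1$ is a direct sum of copies of the pairwise non-isomorphic indecomposable representations*
$$\mathbb C,\ \ H,\ \ L,\ \ S,\ \ \tilde H,\ \ \tilde H^\vee,\qquad E_p,\ \ E_p^\vee,\ \ \tilde E_p,\ \ \tilde E_p^\vee\quad(p\in\mathbb P^1).$$

In particular, the four previously known indecomposable representations account for all the representations exactly up to the dimension $2g^2-g-2$. We also obtain the following sharp thresholds.

**Theorem C** (§3.3). *Let $g\geq15$.*

1. *The least dimension of a representation of $\Gamma_g$ which does not factor through $\mathrm{Sp}_{2g}(\mathbb Z)$ is $2g^2+g-1$.*
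2. *The groups $\Gamma_{g,1}$ and $\Gamma_g^1$ have finitely many isomorphism classes of $n$-dimensional representations if and only if $n<2g^2+g-1$.*
3. *The least dimension of a representation of $\Gamma_{g,1}$ which is non-trivial on the Johnson kernel is $2g^2+3g-1$.*

**Methods.** As a preliminary step, we identify the possible composition factors. We use a version in several variables of the twist-linearity of Humphries and Johnson [HJ89].

We then show that, in our ranges, two non-split extensions can never be stacked. The obstruction is the image of one extension class under the connecting homomorphism of the other. For $\tilde H$, this homomorphism is a contraction of twisted Mumford–Morita–Miller classes, computed by Kawazumi and Soulié [KS23]. We detect the other obstructions on commuting bounding pair maps, a technique which goes back at least to Hain [Hai97].

**Perspectives.** The condition $g\geq15$ comes from the crude estimate of Lemma 2.3, and we have not tried to optimise it. The earlier results quoted above also cover smaller genera.

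**Outline.** In §1, we collect the facts that we use about Dehn twists and twisted cohomology. We determine the irreducible representations of dimension less than $d(g)$ in §2. We study their extensions and prove Theorems A–C in §3.

**Conventions and notations.** Representations are complex and finite-dimensional, and $V^\vee$ is the dual of $V$. Curves are simple, closed and taken up to isotopy. We write $[a]$ for the homology class of an oriented curve $a$, and $x\cdot y$ for the intersection pairing. The Dehn twist about $a$ is $T_a$, and $N_a:=T_a-1$ in any given representation. A representation is *symplectic* if it is pulled back from an algebraic representation of $\mathrm{Sp}_{2g}(\mathbb C)$. We view representations of $\Gamma_g^1$ and $\Gamma_g$ as representations of $\Gamma_{g,1}$.

## 1. Preliminaries and recollections

We review some properties of Dehn twists in §1.1, and the extensions between symplectic representations in §1.2. Throughout, $g\geq3$.

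### 1.1. Curves and Dehn twists

We refer to [FM12] for the following facts. A *cut system* of size $r$ is a sequence $\sigma=(a_1,\dots,a_r)$ of disjoint oriented curves with connected complement. The group $\Gamma_{g,1}$ is perfect, and it acts transitively on the cut systems of a given size. The stabiliser of $\sigma$ is the image of the mapping class group of the surface cut along $\sigma$. If $r\leq g-2$, this stabiliser is generated by the twists $T_c$ such that $(\sigma,c)$ is a cut system.

We need two explicit generating sets; see [FM12, §4.4] and [LP01]. Each consists of the twists about finitely many non-separating curves, any two of which meet at most once.

* **(G0)** The Humphries generators of $\Gamma_{g,1}$. Their intersection graph is a tree.
* **(G1)** For the surface cut along a non-separating curve $c$, the Humphries generators in genus $g-1$, with the first meridian replaced by three parallel meridians separated by the two copies of $c$.

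In (G1), a short arc joining the two copies of $c$ closes up to a curve $b$. This curve meets $c$ once, meets the middle meridian once, and misses all the other generating curves.

**Lemma 1.1.** *Any two homologous oriented non-separating curves of $\Sigma_{g,1}$ are joined by a sequence of such curves in which consecutive terms are disjoint.*

*Proof.* For the closed surface, this is [Put08, Th. 1.9]. A pair of disjoint curves of the closed surface lifts to $\Sigma_{g,1}$, so it suffices to join two lifts $c$ and $c'$ of the same curve. These differ by a point-pushing map. The fundamental group of the closed surface is generated by simple loops meeting $c$ at most once. Pushing along such a loop takes $c$ to a curve disjoint from $c$. Hence a word in these loops provides the required sequence. ∎

### 1.2. Symplectic representations and their extensions

Bass, Milnor and Serre [BMS67, §16] prove that every representation of $\mathrm{Sp}_{2g}(\mathbb Z)$ agrees with an algebraic one on a subgroup of finite index. In particular, every such representation is semisimple and has trivial first cohomology.

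**Lemma 1.2.** *A representation $\rho$ of $\mathrm{Sp}_{2g}(\mathbb Z)$ in which the transvections act unipotently is algebraic.*

*Proof.* Let $\rho_0$ be an algebraic representation which agrees with $\rho$ on a subgroup of finite index. For a transvection $t$, the matrices $\rho(t)$ and $\rho_0(t)$ are unipotent and have the same $n$-th power for some $n\geq1$. Hence they are equal, and the transvections generate the group. ∎

**The Johnson homomorphism.** Let $\mathcal I_{g,1}$ and $\mathcal I_g$ be the Torelli groups. By [Joh80, Joh85], the Johnson homomorphism $\tau$ induces equivariant isomorphisms
$$H_1(\mathcal I_{g,1};\mathbb C)\cong\Lambda^3H\cong W\oplus H,\qquad H_1(\mathcal I_g;\mathbb C)\cong W .$$
The kernel of $\tau$ is the *Johnson kernel*, and it contains the boundary twist.

Suppose that a bounding pair of class $x$ cuts off a subsurface not containing the boundary, whose handles have symplectic element $\omega'$. Then $\tau$ sends the associated bounding pair map to $\pm\,\omega'\wedge x$.

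**Proposition 1.3.** *Let $\Gamma$ be $\Gamma_{g,1}$ or $\Gamma_g$, with Torelli group $\mathcal I$. For symplectic representations $X$ and $Y$, restriction to $\mathcal I$ is an isomorphism*
$$\mathrm{Ext}^1_\Gamma(X,Y)\cong\mathrm{Hom}_{\mathrm{Sp}}\big(H_1(\mathcal I;\mathbb C),\mathrm{Hom}(X,Y)\big).$$

*Proof.* This is well known. Injectivity follows from the five-term exact sequence and the vanishing of the first cohomology of $\mathrm{Sp}_{2g}(\mathbb Z)$. Surjectivity holds because $\tau$ extends to a crossed homomorphism $\Gamma\to H_1(\mathcal I;\mathbb C)$, by Morita [Mor93]. ∎

Let $X,Y\in\{\mathbb C,H,L,S\}$. These representations are self-dual, so $\mathrm{Ext}^1_\Gamma(X,Y)\cong\mathrm{Ext}^1_\Gamma(Y,X)$. The action of $-1\in\mathrm{Sp}_{2g}(\mathbb Z)$ shows that this group vanishes unless exactly one of $X$ and $Y$ is $H$. Writing $V_\lambda$ for the irreducible representation of highest weight $\lambda$, we have
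$$H\otimes L\cong V_{(2,1)}\oplus W\oplus H,\qquad H\otimes S\cong V_{(3)}\oplus V_{(2,1)}\oplus H .$$
Hence the dimension of $\mathrm{Ext}^1_\Gamma(H,Y)$ is given by
$$\begin{array}{c|ccc} Y&\mathbb C&L&S\\\hline \Gamma_{g,1}&1&2&1\\ \Gamma_g&0&1&0\end{array}\tag{1.1}$$

We now make these classes explicit. For $v\in H$, we define
$$k(x\wedge y\wedge z):=(x\cdot y)z+(y\cdot z)x+(z\cdot x)y,$$
$$\iota_v(x\wedge y\wedge z):=(v\cdot x)\,y\wedge z+(v\cdot y)\,z\wedge x+(v\cdot z)\,x\wedge y .$$
The extensions $\tilde H$ and $\tilde H^\vee$ correspond to non-zero multiples of $k$. For $p=[\alpha:\beta]$, the extension $E_p$ corresponds to the map $R_p\colon\Lambda^3H\to\mathrm{Hom}(H,L)$ given by
$$R_p(t)v:=\alpha\,\iota_vt+\beta\,v\wedge k(t)\pmod\omega .\tag{1.2}$$
Since $k(\omega\wedge z)=(g-1)z$ and $\iota_v(\omega\wedge z)=-v\wedge z+(v\cdot z)\omega$, we have $E=E_{[g-1:1]}$.

**The contraction formula.** The group $H^1(\Gamma_{g,1};H)$ is spanned by the twisted Mumford–Morita–Miller class $m_{1,1}$. Let $g\geq9$. By [KS23, §3.1], the connecting homomorphism $\delta\colon H^1(\Gamma_{g,1};H)\to H^2(\Gamma_{g,1};\mathbb C)$ of $\tilde H$ is the contraction with $m_{1,1}$. The contraction formula of Kawazumi and Morita [KM01, Th. 6.2] then gives
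$$\delta(m_{1,1})=-e_1 .\tag{1.3}$$
Here $e_1$ is the first Mumford–Morita–Miller class, which is non-zero [Mor87].

## 2. Irreducible representations

In this section, we determine the composition factors which occur in Theorems A and B; see Theorem 2.8. We introduce the degree of a representation in §2.1, treat the degrees at most two in §2.2, and bound the dimension in higher degrees in §2.3.

### 2.1. The degree of a representation

For a cut system $\sigma=(a_1,\dots,a_r)$, we write $N_\sigma:=N_{a_1}\cdots N_{a_r}$.

**Definition 2.1.** The *degree* of a non-zero representation $V$ of $\Gamma_{g,1}$ is the largest size of a cut system $\sigma$ such that $N_\sigma\neq0$.

The degree does not increase on passing to a subquotient. The representations $\mathbb C$ and $H$ have degrees $0$ and $1$.

**Lemma 2.2.** *Suppose that $V$ has degree at most $r$, with $r\leq g-2$.*

1. *For a cut system $\sigma$ of size $r$, the stabiliser of $\sigma$ acts trivially on $N_\sigma V$.*
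2. *For any cut system $(a_1,\dots,a_m)$, every monomial of degree $r+1$ in the $N_{a_i}$ vanishes.*

*Proof.* The generators of the stabiliser recalled in §1.1 act trivially on $N_\sigma V$, which gives (1).

We prove (2) by descending induction on the number $m$ of curves occurring in the monomial. The case $m=r+1$ holds by definition. If $m\leq r$, we write the monomial as $N_{a_i}\mu$, where $\mu$ still involves all $m$ curves. By induction, $N_c\mu=0$ whenever $(a_1,\dots,a_m,c)$ is a cut system. So the stabiliser of $(a_1,\dots,a_m)$ acts trivially on $\mu V$, and this stabiliser contains $T_{a_i}$. ∎

When $3r\leq g$, we fix $r$ disjoint subsurfaces of genus $3$ with one boundary component. Their mapping class groups $G_1,\dots,G_r$ commute with each other. Since $G_i$ is perfect, the augmentation ideal $J_i\subset\mathbb C[G_i]$ satisfies $J_i^2=J_i$.

**Lemma 2.3.** *If $3r\leq g$ and $V$ has degree at least $r$, then some composition factor of $V$ has degree at least $r$ and dimension at least $6^r$.*

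*Proof.* We choose a cut system $\sigma$ with one curve in each subsurface. The ideal $J:=J_1\cdots J_r$ of $\mathbb C[G_1\times\dots\times G_r]$ contains $N_\sigma$, so $JV\neq0$. Since $J^2=J$, it acts non-trivially on some composition factor $U_1\boxtimes\dots\boxtimes U_r$ of the restriction of $V$.

Each $U_i$ is then non-trivial. Hence $N_\sigma\neq0$ on this factor, and $\dim U_i\geq6$ by [FH13, Kor23]. Finally, this factor occurs in the restriction of some composition factor of $V$. ∎

### 2.2. Twist-linear systems

**Definition 2.4.** A *twist-linear system of order $r$* in $V$ is a non-zero $\Gamma_{g,1}$-equivariant map $v$ from the set of cut systems of size $r$ to $V$, such that
$$N_aN_b\,v(\sigma)=-v(\sigma)\tag{2.1}$$
whenever $a$ is a curve of $\sigma$, and $b$ meets $a$ once and misses the other curves of $\sigma$.

By change of coordinates, it is enough to check (2.1) for one pair $(\sigma,b)$ for each position of $a$ in $\sigma$.

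We explain the terminology. Write $v=v(\sigma)$ and $w=N_bv$. We have $T_av=v$ by equivariance, and $T_aT_bv=w$ by (2.1). The braid relation then gives $T_bw=w$. Thus
$$T_av=v,\qquad T_bv=v+w,\qquad T_aw=w-v,\qquad T_bw=w .\tag{2.2}$$
The classes $[a]$ and $N_b[a]$ satisfy the same formulas. So, when a curve of $\sigma$ varies in a one-holed torus which misses the other curves, $v(\sigma)$ is a linear function of its homology class.

**Proposition 2.5.** *A representation $V$ of degree $r$, with $1\leq r\leq g/3$, contains a twist-linear system $v$ of order $r$ such that $v(\sigma)\in N_\sigma V$.*

*Proof.* Let $a_i$ and $b_i$ be two Humphries curves for $G_i$ which meet once. We set $\sigma:=(a_1,\dots,a_r)$, $A_i:=N_{a_i}$ and $B_i:=N_{b_i}$.

Let $M$ be any $G_i$-submodule of $\big(\prod_{j\neq i}A_j\big)V$, and let $d$ be a curve of the $i$-th subsurface. By Lemma 2.2, $N_dA_i$ vanishes on $M$ if $d$ is disjoint from or equal to $a_i$. The same holds for $N_dB_i$ and $b_i$. In particular $A_i^2=B_i^2=0$ on $M$, and the braid relation reads
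$$A_i+A_iB_iA_i=B_i+B_iA_iB_i\quad\text{on }M.\tag{2.3}$$
Multiplying on the left by $A_i$ gives
$$(A_iB_i)^2=-A_iB_i\quad\text{on }M.\tag{2.4}$$

We claim that $A_iB_iA_iM=0$ implies $A_iM=0$. Indeed, (2.3) then gives $A_i=B_i+B_iA_iB_i$ on $M$. No Humphries curve crosses both $a_i$ and $b_i$, so $G_i$ acts trivially on $A_iM$. By conjugation, it acts trivially on $J_iM$. Therefore $J_iM=J_i^2M=0$, which proves the claim.

We start from $A_1\cdots A_r\neq0$ and apply the claim for $i=1,\dots,r$ in turn, taking for $M$ the image of the product of the other factors. We obtain $\prod_iA_iB_iA_i\neq0$. Let $v$ be a non-zero vector in the image of this product.

The vector $v$ lies in $N_\sigma V$, so it is fixed by the stabiliser of $\sigma$. Hence $f\sigma\mapsto fv$ is a well-defined equivariant map. It satisfies (2.1) by (2.4). ∎

**Proposition 2.6.** *If an irreducible representation $V$ contains a twist-linear system of order $1$ or $2$, then the Torelli group acts trivially on $V$.*

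*Proof.* We may assume that $V$ is non-trivial, so that it has no non-zero fixed vector. Let $v$ be a twist-linear system of the least order $r\in\{1,2\}$. Its values span $V$. It therefore suffices to show that they only depend on the homology classes of the curves.

*Step 1: linearity in each variable.* If $r=1$, we set $w(a):=v(a)$ and $G:=\Gamma_{g,1}$, and we let $\{c_i\}$ be the curves of (G0). If $r=2$, we fix an oriented non-separating curve $c$ with stabiliser $G$. We then set $w(a):=v(a,c)$ and let $\{c_i\}$ be the curves of (G1). We orient the $c_i$ arbitrarily.

Let $U$ be the vector space with basis $\{c_i\}$. We let the free group on symbols $t_j$ act on $U$ by $t_j(c_i)=c_i+\varepsilon_{ji}c_j$, where $T_{c_j}[c_i]=[c_i]+\varepsilon_{ji}[c_j]$. It acts on $H$ and $V$ through $t_j\mapsto T_{c_j}$. Any two of the curves meet at most once, so (2.2) shows that the linear maps
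$$h\colon U\to H,\quad c_i\mapsto[c_i],\qquad\qquad\bar w\colon U\to V,\quad c_i\mapsto w(c_i)$$
are both equivariant.

Let $z=\sum z_ic_i\in\ker h$. The coefficient of $c_j$ in $t_jz-z$ is $\pm h(z)\cdot[c_j]=0$. So $z$ is fixed by the free group, and $u:=\bar w(z)$ is fixed by $G$. We claim that $u=0$. This is clear if $r=1$.

If $r=2$, let $b$ be the curve described after (G1). Since $h(z)\cdot[b]=0$, the coefficient of the middle meridian in $z$ vanishes. So all the curves occurring in $z$ miss $b$, and (2.1) gives
$$N_cN_bu=\sum_iz_i\,N_cN_b\,v(c_i,c)=-u .$$
If $u$ were non-zero, then $fc\mapsto fu$ would be a twist-linear system of order $1$. This contradicts the minimality of $r$.

Hence $\bar w=F\circ h$ for a linear map $F$ on the image of $h$. The group $G$ acts transitively on the oriented curves on which $w$ is defined. By equivariance, $w(a)=F([a])$ for all of them. This ends the proof if $r=1$.

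*Step 2: the case $r=2$.* We apply Step 1 to both variables. For each oriented non-separating curve $c$, we obtain linear maps $F_c,F'_c\colon[c]^\perp\to V$ such that
$$v(a,c)=F_c([a])=F'_a([c]).$$
Let $c$ and $c'$ be distinct, disjoint and homologous. The space $[c]^\perp$ is spanned by the classes of the curves $a$ which are non-separating in a component of the complement of $c\cup c'$. For such a curve, $(a,c)$ and $(a,c')$ are cut systems, and
$$F_c([a])=F'_a([c])=F'_a([c'])=F_{c'}([a]).$$
Thus $F_c=F_{c'}$. By Lemma 1.1, the map $F_c$ only depends on $[c]$, which ends the proof. ∎

**Corollary 2.7.** *For $g\geq6$, an irreducible representation of $\Gamma_{g,1}$ of degree at most $2$ is isomorphic to $\mathbb C$, $H$, $L$ or $S$.*

*Proof.* In degree $0$, the representation is trivial. Otherwise, it factors through $\mathrm{Sp}_{2g}(\mathbb Z)$ by Propositions 2.5 and 2.6. We have $N_a^3=0$ by Lemma 2.2, so the representation is some $V_\lambda$ by Lemma 1.2.

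The restriction of $V_\lambda$ to $\mathrm{SL}_2^g$ contains $\mathrm{Sym}^{\lambda_1}\boxtimes\dots\boxtimes\mathrm{Sym}^{\lambda_g}$. Hence $\prod_iN_{a_i}^{\lambda_i}\neq0$ for a cut system $(a_1,\dots,a_g)$, and Lemma 2.2 gives $\sum_i\lambda_i\leq2$. ∎

### 2.3. Dimension estimates

**Theorem 2.8.** *For $g\geq15$, an irreducible representation $V$ of $\Gamma_{g,1}$ of dimension less than $d(g)$ is isomorphic to $\mathbb C$, $H$, $L$ or $S$.*

*Proof.* By Corollary 2.7, it suffices to show that $\dim V\geq d(g)$ if $V$ has degree $r\geq3$. We note that
$$d(g)=8\tbinom g3+2g(g-2).$$

Let $n:=\lfloor g/3\rfloor\geq5$. We have $d(g)<\binom{6n+4}3<6^n$. The last inequality reads $5984<7776$ for $n=5$, and follows by induction in general. So Lemma 2.3 settles the case $r\geq n$, and we assume that $r<n$.

We fix $g$ disjoint one-holed tori with standard curves $a_i,b_i$ and homology groups $H_i$. Let $D$ be the product of their mapping class groups. Every permutation of the tori is realised by a mapping class. Therefore, the multiset of composition factors of $V|_D$ is invariant under permutation of the indices.

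Let $v$ be the system of Proposition 2.5. By (2.2), the vector $v(a_1,\dots,a_r)$ generates a $D$-module isomorphic to $H_1\boxtimes\dots\boxtimes H_r$, on which the other factors of $D$ act trivially. Hence $\dim V\geq2^r\binom gr$. If $4\leq r<n$, this is at least $16\binom g4>d(g)$.

It remains to treat $r=3$. Let $\Gamma_{g-1,1}$ be supported on a subsurface which contains the last $g-1$ tori and misses the first one. Let $M$ be the $\Gamma_{g-1,1}$-module generated by $v(a_1,a_2,a_3)$. It has degree at most $2$ because $M\subset N_{a_1}V$. It has degree exactly $2$ because $N_{b_2}N_{b_3}v(a_1,a_2,a_3)\neq0$.

By Lemma 2.3 and Corollary 2.7, $M$ has a composition factor $U$ which is the representation $L$ or $S$ of genus $g-1$. By (2.2), we have $M+N_{b_1}M\cong H_1\boxtimes M$. So $H_1\boxtimes U$ is a subquotient of $V$, and we restrict it to $D$.

* If $U=L$, we find $H_1\boxtimes H_2\boxtimes H_3$ and $g-2$ copies of $H_1$. By symmetry, $\dim V\geq8\binom g3+2g(g-2)$.
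* If $U=S$, we find $H_1\boxtimes H_2\boxtimes H_3$ and $H_1\boxtimes\mathrm{Sym}^2H_2$. By symmetry, $\dim V\geq8\binom g3+6g(g-1)$.

In both cases, $\dim V\geq d(g)$. ∎

## 3. Extensions: obstructions and classification

From now on, $g\geq15$. We compute the obstructions to stacking extensions in §3.1, deduce the classification in §3.2, and prove Theorem C in §3.3.

### 3.1. Obstructions to iterated extensions

We say that a representation has *type* $(X,Y,Z)$ if it has a unique composition series, whose factors are $X$, $Y$ and $Z$ from top to bottom. Its two subquotients of length two are then non-split.

**Proposition 3.1.**

1. *The group $\Gamma_{g,1}$ has no representation of type $(\mathbb C,H,\mathbb C)$, $(H,\mathbb C,H)$, $(\mathbb C,H,L)$ or $(L,H,\mathbb C)$.*
2. *The group $\Gamma_g$ has no representation of type $(H,L,H)$ or $(L,H,L)$.*

*Proof.* A representation of type $(\mathbb C,H,\mathbb C)$ has $\tilde H$ as a submodule, by (1.1). It thus defines a class in $H^1(\Gamma_{g,1};\tilde H)$ which lifts a non-zero multiple of $m_{1,1}$. This contradicts (1.3).

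For the other types, let $\phi\colon\Lambda^3H\to\mathrm{Hom}(X,Y)$ and $\psi\colon\Lambda^3H\to\mathrm{Hom}(Y,Z)$ be the non-zero maps given by Proposition 1.3. An element $f\in\mathcal I_{g,1}$ acts by a block unitriangular matrix, whose blocks next to the diagonal are $\phi(\tau f)$ and $\psi(\tau f)$. If $f$ and $f'$ commute, comparing the corner blocks of $ff'$ and $f'f$ gives
$$\psi(t)\phi(t')=\psi(t')\phi(t),\qquad\text{where }t=\tau f,\ t'=\tau f'.\tag{3.1}$$
This condition is unchanged if we rescale $\phi$ or $\psi$.

In the rest of the proof, $a_i,b_i$ denote a standard symplectic basis of $H$, with $a_i\cdot b_i=1$, and $\omega_i:=a_i\wedge b_i$. We consider
$$t_1:=\omega_1\wedge a_2,\qquad t_2:=\omega_3\wedge a_4,\qquad t_3:=(\omega_1+\omega_2)\wedge a_3 .$$
Each of the pairs $(t_1,t_2)$ and $(t_1,t_3)$ is realised by two disjoint bounding pairs, so it satisfies (3.1). We have $k(t_1)=a_2$, $k(t_2)=a_4$ and $k(t_3)=2a_3$.

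*Type $(H,\mathbb C,H)$.* For $(t_1,t_2)$, the condition (3.1) reads $(v\cdot a_4)a_2=(v\cdot a_2)a_4$ for all $v\in H$. It fails for $v=b_2$.

*Types $(\mathbb C,H,L)$ and $(L,H,\mathbb C)$.* These are dual to each other, so we treat the first one. We may take $\phi=k$ and $\psi=R_{[\alpha:\beta]}$ as in (1.2). The pair $(t_1,t_2)$ gives $\beta\,a_4\wedge a_2=\beta\,a_2\wedge a_4$, so $\beta=0$. The pair $(t_1,t_3)$ then gives $0=\alpha\,a_3\wedge a_2$, so $\alpha=0$. This contradicts $\psi\neq0$.

For the two remaining types, we set $R:=R_{[g-1:1]}$. The invariant form on $L$ is
$$(x\wedge y,\,z\wedge w):=(x\cdot z)(y\cdot w)-(x\cdot w)(y\cdot z)-\tfrac1g(x\cdot y)(z\cdot w).$$
We define $R(t)^*\colon L\to H$ by $v\cdot R(t)^*q=(R(t)v,q)$. By (1.1), the non-split extensions of $\Gamma_g$-modules between $H$ and $L$ are given, up to scalars, by $R$ and $R^*$.

*Type $(H,L,H)$.* The condition (3.1) implies $(R(t_1)b_2,R(t_2)b_4)=(R(t_2)b_2,R(t_1)b_4)$. However,
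$$(R(t_1)b_2,R(t_2)b_4)=\big((g-1)\omega_1+\omega_2,\ (g-1)\omega_3+\omega_4\big)=-g,$$
$$(R(t_2)b_2,R(t_1)b_4)=(b_2\wedge a_4,\ b_4\wedge a_2)=1 .$$

*Type $(L,H,L)$.* For $q:=a_5\wedge b_2$, we compute $R(t_1)^*q=a_5$ and $R(t_2)^*q=0$. Hence $R(t_2)R(t_1)^*q=a_5\wedge a_4\neq0$, whereas $R(t_1)R(t_2)^*q=0$. This contradicts (3.1). ∎

### 3.2. The classification

We call a representation *small* if it is either a representation of $\Gamma_g$ of dimension less than $d(g)$, or a representation of $\Gamma_{g,1}$ of dimension less than $2g^2+3g-1$. By Theorem 2.8, its composition factors are among $\mathbb C$, $H$, $L$ and $S$.

**Remark 3.2.** For a small representation of $\Gamma_{g,1}$, counting dimensions gives three restrictions. At most one composition factor is $L$ or $S$. If $L$ occurs, then $H$ occurs at most once. If $S$ occurs, then $H$ does not occur.

We denote by $\mathrm{rad}\,V$ the smallest submodule of $V$ with semisimple quotient.

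**Proposition 3.3.** *A small representation $V$ satisfies $\mathrm{rad}^2V=0$.*

*Proof.* Suppose that $\mathrm{rad}^2V\neq0$. The module $V/\mathrm{rad}^3V$ is a sum of submodules with simple top, so one of them, say $M'$, satisfies $\mathrm{rad}^2M'\neq0$. Let $M$ be the quotient of $M'$ by a submodule which is maximal among those not containing $\mathrm{rad}^2M'$. Then $M$ has a simple top $X$ and a simple socle $Z=\mathrm{rad}^2M$.

Let $Y$ be a simple summand of $\mathrm{rad}\,M/\mathrm{rad}^2M$. Since the top is simple, the multiplicity of $Y$ is at most $\dim\mathrm{Ext}^1(X,Y)$. Since the socle is simple, $\mathrm{Ext}^1(Y,Z)\neq0$. We now apply (1.1) and Remark 3.2.

* For $\Gamma_g$, the module $M$ has type $(H,L,H)$ or $(L,H,L)$.
* For $\Gamma_{g,1}$ and $X=H$, we have $Z=H$. Then neither $L$ nor $S$ occurs, so $M$ has type $(H,\mathbb C,H)$.
* For $\Gamma_{g,1}$ and $X\neq H$, we have $Y=H$, so $S$ does not occur. The multiplicity of $Y$ is one, by (1.1) if $X=\mathbb C$ and by Remark 3.2 if $X=L$. So $M$ has type $(\mathbb C,H,\mathbb C)$, $(\mathbb C,H,L)$ or $(L,H,\mathbb C)$.

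Each case contradicts Proposition 3.1. ∎

A small representation is therefore an extension of semisimple modules
$$0\to\bigoplus_YY\otimes Q_Y\to V\to\bigoplus_XX\otimes P_X\to0,$$
where $P_X$ and $Q_Y$ are multiplicity spaces. Its class lies in $\bigoplus_{X,Y}\mathrm{Ext}^1(X,Y)\otimes\mathrm{Hom}(P_X,Q_Y)$.

Only the terms in which exactly one of $X$ and $Y$ is $H$ can be non-zero. Hence $V$ is the direct sum of an extension
$$0\to Q_{\mathbb C}\oplus(L\otimes Q_L)\oplus(S\otimes Q_S)\to V'\to H\otimes P_H\to0\tag{3.2}$$
and of the dual of an extension of the same form. It remains to decompose $V'$.

**Theorem 3.4.** *A small representation of $\Gamma_g$ is a direct sum of copies of $\mathbb C$, $H$, $L$, $S$, $E$ and $E^\vee$.*

*Proof.* By (1.1), the class of (3.2) is a single linear map $P_H\to Q_L$. Choosing bases in which this map is diagonal decomposes $V'$ into copies of $\mathbb C$, $H$, $L$, $S$ and $E$. ∎

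**Theorem 3.5.** *A small representation of $\Gamma_{g,1}$ is a direct sum of copies of the representations listed in Theorem B. These are indecomposable, pairwise non-isomorphic and trivial on the Johnson kernel. In particular, they factor through $\Gamma_g^1$.*

*Proof.* We may assume that $P_H\neq0$ in (3.2). Then $Q_S=0$ by Remark 3.2.

If $Q_L=0$, the class of (3.2) is a linear map $P_H\to Q_{\mathbb C}$. So $V'$ is a direct sum of copies of $\mathbb C$, $H$ and $\tilde H$.

If $Q_L\neq0$, then $P_H$ and $Q_L$ are one-dimensional. The class of (3.2) is a pair $(x,y)\in Q_{\mathbb C}\oplus\mathrm{Ext}^1(H,L)$. Up to trivial summands, $V'$ is $H\oplus L$ or $\tilde H\oplus L$ if $y=0$, and it is $E_{[y]}$ or $\tilde E_{[y]}$ if $y\neq0$.

Each listed representation has a simple top or a simple socle, so it is indecomposable. Tops and socles distinguish them, except within each family indexed by $p$. Since $H$ and $L$ only have scalar endomorphisms, $E_p\cong E_{p'}$ implies $p=p'$. The same then holds for $\tilde E_p$, whose quotient by its fixed vectors is $E_p$, and for the duals.

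Finally, the Torelli group acts on all these representations through $\tau$, by Proposition 1.3. ∎

### 3.3. Sharpness of the bounds

*Proof of Theorem C.* The representations $E_p$ have dimension $2g^2+g-1$ and are non-trivial on the Torelli group. So (1) follows from Theorem 3.4.

By Theorem 3.5, there are finitely many isomorphism classes in each dimension less than $2g^2+g-1$. For each $m\geq0$, the representations $E_p\oplus\mathbb C^m$ are pairwise non-isomorphic by the Krull–Schmidt theorem. This proves (2).

The lower bound in (3) is part of Theorem 3.5, and we now show that it is attained. Let $\pi$ be the fundamental group of $\Sigma_{g,1}$, based on the boundary, and let $\zeta\in\pi$ be the boundary loop. The group $\Gamma_{g,1}$ acts on the complex Malcev Lie algebra $\mathfrak p$ of the largest three-step nilpotent quotient of $\pi$. The graded pieces of $\mathfrak p$ are
$$H,\qquad\Lambda^2H,\qquad V_{(2,1)}\oplus[\omega,H],$$
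where $[\omega,H]\cong H$. The vector $\log\zeta$ is fixed, and its leading term is $\pm\omega$. Hence
$$\mathfrak p/\big(V_{(2,1)}\oplus\mathbb C\log\zeta\big)$$
is a representation with composition factors $H$, $L$ and $H$. Its dimension is $2g^2+3g-1$.

The boundary twist acts on $\pi$ by conjugation by $\zeta^{\pm1}$. It therefore acts on $\mathfrak p$ by $x\mapsto x\pm[\omega,\bar x]$, where $\bar x$ is the image of $x$ in $H$. This action is non-trivial on the quotient. Since the boundary twist belongs to the Johnson kernel, this ends the proof. ∎
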